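# Mirror symmetry for the Hodge numbers of Calabi–Yau and Fano complete intersections in flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove mirror symmetry for all Hodge numbers of ample Calabi–Yau and Fano complete intersections in flag varieties of any Lie type and any dimension, for the mirrors obtained by partitioning Rietsch's superpotential. This covers every Calabi–Yau or Fano complete intersection in a Grassmannian and the anticanonical hypersurfaces of every flag variety. It proves the Hodge-number part of the mirror conjecture of Batyrev, Ciocan-Fontanine, Kim and van Straten. For the Fano varieties it proves the Katzarkov–Kontsevich–Pantev duality, in stringy form, and the conjecture on reducible fibres studied by Przyjalkowski and Shramov. The main tool is an exact formula for the $p$-adic oscillatory integrals of the mirror in terms of twisted Hirzebruch genera of the flag variety.

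## 1. Introduction

### 1.1. Known results

Mirror Calabi–Yau $n$-folds should satisfy $h^{p,r}(X)=h^{n-p,r}(Y)$. The mirror of a Fano manifold $X$ is a Landau–Ginzburg model $Y\to\mathbb A^1$, and Katzarkov, Kontsevich and Pantev [KKP] conjectured the same duality for its Hodge numbers $f^{p,r}$. A related conjecture says that for $n\ge3$ the number $h^{1,n-1}(X)$ equals
$$k_{LG}=\sum_{y\in\mathbb A^1}\big(\#\{\text{irreducible components of }Y_y\}-1\big).$$
Przyjalkowski and Shramov [PS] proved this for complete intersections in projective space. They asked for other ambient spaces, in particular Grassmannians. They also asked whether motivic integration can recover the Hodge number from a singular compactification.

The strongest previous results known to me are these.

* For complete intersections in toric varieties, the duality is due to Batyrev–Borisov [BB] in the Calabi–Yau case and to Harder–Lee [HL] in the Fano case.
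* Fano manifolds of dimensions two and three are treated by Lunts–Przyjalkowski [LP] and Cheltsov–Przyjalkowski [CP].
* Minuscule flag varieties themselves are treated by Qin–Sevenheck–Spacek [QSS].
* For Calabi–Yau complete intersections in Grassmannians, Batyrev, Ciocan-Fontanine, Kim and van Straten [BCKS, §4.1] conjectured a mirror in every dimension. They treated threefolds by conifold transitions. Their equations are degenerate for their Newton polytopes, so the toric theorems do not apply.

### 1.2. The mirror

Let $G$ be a pinned split adjoint semisimple group over $\mathbb Z$. It has Borel subgroups $B=TU$ and $B_-=TU_-$, simple roots $\alpha_i$ $(i\in I)$, simple root subgroups $e_{\pm i}$, and Weyl group $\mathsf W$. Let $\kappa_i:U\to\mathbb G_a$ be the simple root coordinates, and put $\kappa=\sum\kappa_i$.

Let $P=LN$ be the standard parabolic attached to $I_P\subset I$. Let $F=G^\vee/P^\vee$ be the Langlands dual flag variety, of dimension $d=\dim N$. Then
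$$\operatorname{Pic}F=X_*(Z(L))=\bigoplus_{j\notin I_P}\mathbb Z\,\omega_j^\vee .$$

Let $w=w_Lw_0$, where $w_L,w_0$ are the longest Weyl elements of $L$ and $G$, and let $\dot w$ be its Tits representative. Then $\dot w^{-1}N\dot w\subset U_-$. Also, $u\mapsto\dot w^{-1}u\dot w$ maps $U_L=U\cap L$ into $U$ and preserves $\kappa$. Put
$$M=\{x\in N: x\dot w\in B_-U\}.$$
For $x\in M$ there is a unique $\eta(x)\in U$ with $b(x):=x\dot w\,\eta(x)\in B_-$. Put $\Delta=\rho(b)$, computed in the simply connected cover, and $\omega=dx/\Delta$.

We define functions $\varphi_a$ on $M$ and classes $\ell_a\in\operatorname{Pic}F$, indexed by $a\in A=(I\setminus I_P)\sqcup I$:
$$\varphi_j^+=\kappa_j(x),\qquad \ell_j^+=\omega_j^\vee\qquad(j\notin I_P),$$
$$\varphi_i^-=\kappa_i(\eta(x)),\qquad \ell_i^-=-\sum_{j\notin I_P}\langle\alpha_j,w\omega_i^\vee\rangle\,\omega_j^\vee\qquad(i\in I).$$
The $\ell_a$ are nef, and their sum is $\rho^\vee+w_L\rho^\vee=-K_F$. For $c\in C=\mathbb G_m^A$, the function $W_c=\sum c_a\varphi_a$ is Rietsch's mirror of $F$ [Ri]; see also [BK].

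Fix a partition $A=S_0\sqcup S_1\sqcup\dots\sqcup S_k$ and put $\mathcal L_j=\mathcal O_F(\sum_{a\in S_j}\ell_a)$. **We assume that $\mathcal L_1,\dots,\mathcal L_k$ are ample, and that either $S_0=\emptyset$ (the Calabi–Yau case) or $\mathcal L_0$ is ample (the Fano case).**

Let $X\subset F$ be a smooth complete intersection of members of $|\mathcal L_1|,\dots,|\mathcal L_k|$, of dimension $n=d-k\ge1$. Following Givental's recipe, put
$$f_j=\sum_{a\in S_j}c_a\varphi_a,\qquad Y^\circ=\{f_1=\dots=f_k=1\}\subset M,\qquad \Omega=\frac{\omega}{df_1\wedge\dots\wedge df_k}.$$
The potential is $f_0$. It is zero in the Calabi–Yau case.

A *Calabi–Yau model* is a variety $Y$ with canonical singularities, projective over $\mathbb A^1$ and birational to $(Y^\circ,f_0)$ over $\mathbb A^1$, on which $\Omega$ generates the canonical sheaf. In the Calabi–Yau case $Y$ is a projective variety.

**Examples.** The partition $A=S_1$ gives the anticanonical hypersurfaces of any $F$. The partition $A=S_0$ gives $X=F$.

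For $F=\mathrm{Gr}(l,m)$ one has $A=\mathbb Z/m$, each $\ell_a$ is the Plücker class, and
$$\varphi_a=\pm\,p_{a+1,\dots,a+l-1,\,a+l+1}\big/p_{a+1,\dots,a+l}$$
in Plücker coordinates. So every Calabi–Yau or Fano complete intersection occurs. On a torus chart, the $\varphi_a$ become the $m$ groups of monomials of the Eguchi–Hori–Xiong polynomial [MR]. Hence $Y^\circ$ is birational to the mirror of [BCKS]. For $l=1$ it is Givental's model, used in [PS].

### 1.3. Results

Let $Z$ be smooth and $g:Z\to\mathbb A^1$ projective. For general $y$, put
$$f^{p,r}(Z,g)=\dim\operatorname{gr}^pH^{p+r}(Z,Z_y),\qquad E(Z,g)=\sum(-1)^{p+r}f^{p,r}u^pv^r,$$
where $\operatorname{gr}^p$ refers to the Hodge filtration. In the setting of [KKP] these are their numbers $f^{p,r}$, by [Ha]. For $g=0$ they are the Hodge numbers of $Z$, and we write $E(Z)$.

Let $Z\to Y$ be a log resolution of a Calabi–Yau model, with $\operatorname{div}\Omega=\sum\delta_iD_i$. Put $D_J=\bigcap_{i\in J}D_i$ and
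$$E_{\rm st}(Y,f_0)=\sum_JE(D_J,f_0)\prod_{i\in J}\gamma_i(uv),\qquad \gamma_i(q)=\frac{q-1}{q^{\delta_i+1}-1}-1 .$$
This is independent of $Y$ and $Z$ (§2). For $f_0=0$ it is Batyrev's stringy $E$-function [Ba]. As in the toric case, one needs it because a smooth Calabi–Yau model is not guaranteed to exist.

**Theorem A.** *For general $c$, a Calabi–Yau model exists, and*
$$E_{\rm st}(Y,f_0;u,v)=(-u)^nE(X;u^{-1},v).$$
*In particular $h^{p,r}(X)=h^{n-p,r}_{\rm st}(Y)$ in the Calabi–Yau case. In the Fano case, $h^{p,r}(X)=f^{n-p,r}(Y,f_0)$ for every smooth Calabi–Yau model.*

**Corollary B.** *In the Fano case with $n\ge3$, Calabi–Yau models with terminal singularities exist, and each of them satisfies $k_{LG}=h^{1,n-1}(X)$.*

Both follow from a local formula. Let $K$ be a $p$-adic field with integers $O$, maximal ideal $\mathfrak p=(\varpi)$ and residue field $\mathbb F_q$. Let $\psi$ be a character of $K$ that is trivial on $\mathfrak p$ but not on $O$. For $c\in C(K)$ and a $K$-theory class $\mathcal E$ on $F$, put
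$$\mathcal B(c)=q^d\int_{\{x\in M(K)\,:\ c_a\varphi_a(x)\in O\ \forall a\}}\psi(W_c)\,|\omega|,\qquad \langle\mathcal E\rangle=(-1)^d\sum_i(-q)^i\chi(F,\Omega_F^i\otimes\mathcal E).$$

**Theorem C.** *The integral converges absolutely.*

1. *If all $c_a$ are units, then $\mathcal B(c)=\sum_{x\in M(\mathbb F_q)}\psi(W_c(x))$.*
2. *If $\nu=\sum\operatorname{val}(c_a)\ell_a$ is ample, then $\mathcal B(c)=\langle\mathcal O_F(\nu)\rangle$.*

Part 2 is a non-archimedean analogue of the mirror symmetric Gamma conjecture [Ir, Ch]. A Fourier transform converts Theorem C into a stringy point count of $Y$, so no explicit resolution is needed. We then combine a weight bound, duality and the Hirzebruch genus, in the manner of Danilov–Khovanskii [DK]. Non-ample $\mathcal L_j$, and multidegrees that do not come from a partition of $A$, are not treated.

We write $\chi_{-q}(X)=\sum_p(-q)^p\chi(X,\Omega_X^p)=E(X;q,1)$.

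## 2. Hodge numbers from point counts

Let $\mathcal P$ be a perverse sheaf on $\mathbb A^1$ that is lisse at $y$. By Artin vanishing, $H^i(\mathbb A^1,y;\mathcal P)=0$ for $i\neq0$. If $\mathcal P$ is a pure Hodge module of weight $m$, put
$$\epsilon(\mathcal P)=\sum_p\dim\operatorname{gr}^pH^0(\mathbb A^1,y;\mathcal P)\,u^pv^{m-p}.$$
Extend $\epsilon$ additively to complexes of mixed Hodge modules. Define it on $K_0(\mathrm{Var}/\mathbb A^1)$ by $\epsilon[V,g]=\epsilon(Rg_!\mathbb Q)$.

Then $\epsilon(\mathbb L\alpha)=uv\,\epsilon(\alpha)$, where $\mathbb L$ is the Lefschetz class. The map $\epsilon$ kills constant sheaves, and $\epsilon[V,0]$ is the Hodge–Deligne polynomial $E_c(V)$.

If $Z$ is smooth of dimension $m$ and $g$ is projective, then ${}^pH^i(Rg_*\mathbb Q)$ is pure of weight $i$. Hence $\epsilon[Z,g]=E(Z,g)$. Moreover
$$E(Z,g;u,v)=(uv)^mE(Z,g;v^{-1},u^{-1}),\tag{2.1}$$
$$E(Z,g;u,1)=u^mE_c(Z;u^{-1},1)-E(Z_y;u,1).\tag{2.2}$$
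The first identity is relative hard Lefschetz. The second follows from the exact sequence of the pair and Poincaré duality.

The class $\sum_J[D_J]\prod_{i\in J}\gamma_i(\mathbb L)$ is, up to a fixed power of $\mathbb L$, the motivic integral of $\Omega$ relative to $\mathbb A^1$. By change of variables, exactly as in [Ba], $E_{\rm st}(Y,f_0)$ therefore depends only on the birational class of $(Y^\circ,f_0,\Omega)$. Compare [Q] for smooth models. Since $\gamma_i(q^{-1})=q^{-1}\gamma_i(q)$, formulas (2.1) and (2.2) also hold for the stringy invariants of $Y$, with $m=n$.

The next lemma is a relative form of an argument of Ito [It] and Katz [Ka].

**Lemma 2.1.** *Let $\alpha\in K_0(\mathrm{Var}/\mathbb A^1_{\mathbb Q})$. Suppose its fibrewise point count vanishes on $\mathbb A^1(\mathbb F_q)$ for all finite fields of large characteristic. Then $\epsilon(\alpha)=0$.*

*Proof.* By resolution of singularities, $\alpha=[Z_+,g_+]-[Z_-,g_-]$ with $Z_\pm$ smooth and projective over $\mathbb A^1$. Choose a common regular value $y\in\mathbb Q$.

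Modulo a large prime, the complexes $Rg_{\pm*}\mathbb Q_\ell$ have the same trace functions. So they have the same class in the Grothendieck group [La, 1.1.2]. Their $m$-th perverse cohomology sheaves $\mathcal P^m_\pm$ are pure of weight $m$, so $[\mathcal P_+^m]=[\mathcal P_-^m]$ for each $m$. Thus Frobenius has the same trace on the two spaces
$$H^m(Z_\pm,Z_{\pm,y})=H^0(\mathbb A^1,y;\mathcal P_\pm^m).$$
By Chebotarev, the corresponding representations of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ have the same semisimplification.

Apply the de Rham comparison theorem for arbitrary varieties [Be] to $H^*(Z_\pm)\to H^*(Z_{\pm,y})$. It shows that the numbers $f^{p,m-p}(Z_\pm,g_\pm)$ are the Hodge–Tate multiplicities of this semisimplification. ∎

## 3. Geometry of the mirror

The torus $T$ acts on $M$ by conjugation. It preserves $\omega$, since $dx$ and $\Delta$ both have weight $\rho-w\rho$. The functions $\varphi_j^+$ and $\varphi_i^-$ have weights $\alpha_j$ and $w\alpha_i$.

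Regard $t\in Z(L)$ as the point of $C$ with $c_j^+=\alpha_j(t)$ and $c_i^-=1$. Then pullback by $\prod_i(w\omega_i^\vee)(c_i^-)^{-1}\in T$ takes $W_c$, term by term, to $W_t$, where
$$t=\prod_a\ell_a(c_a).\tag{3.1}$$

Fix a reduced word $w=s_{i_1}\cdots s_{i_d}$. The roots of $N$ are $\beta_l=s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l}$. The following coordinates are standard [Ri, BK].

**Lemma 3.1.** *The equation $\eta(x)^{-1}=e_{i_1}(\zeta_1)\cdots e_{i_d}(\zeta_d)$ defines birational coordinates on $M$, in which*
$$\varphi_i^-=-\sum_{i_l=i}\zeta_l,\qquad \Delta=\pm\prod_l\zeta_l^{-\langle\rho,\beta_l^\vee\rangle},\qquad \omega=\pm\bigwedge_l d\log\zeta_l .$$

*Proof.* Apply, from right to left, the identity
$$e_i(\zeta)=e_{-i}(1/\zeta)\,\alpha_i^\vee(\zeta)\,\dot s_i\,e_{-i}(1/\zeta).\tag{3.2}$$
This gives
$$e_{i_l}(\zeta_l)\cdots e_{i_d}(\zeta_d)\in U_-h_l\prod_{m\ge l}\dot s_{i_m}e_{-i_m}(z_m).$$
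Here $h_{d+1}=1$ and $h_l=\alpha_{i_l}^\vee(\zeta_l)\,s_{i_l}(h_{l+1})$, and $z_l-\alpha_{i_l}(h_{l+1})/\zeta_l$ depends only on $\zeta_{l+1},\dots,\zeta_d$.

So $x\dot w=\prod_m\dot s_{i_m}e_{-i_m}(z_m)$, $dx=\pm dz$, and $\Delta=\rho(h_1)^{-1}$ with $h_1=\prod\beta_l^\vee(\zeta_l)$. Finally, $\alpha_{i_l}(h_{l+1})/\zeta_l=\rho(h_{l+1})/\rho(h_l)$ gives $dz=\pm\Delta\bigwedge d\log\zeta_l$. ∎

**Lemma 3.2.** *Let $D$ be a prime divisor on a smooth variety birational to $M$. Then $\operatorname{ord}_D\omega\ge-1$. If equality holds, some $\varphi_a$ has a pole along $D$.*

*Proof.* The invariant form of a torus has at most simple poles, and has them only along nontrivial monomial valuations. Suppose $\operatorname{ord}_D\omega=-1$ and all $\varphi_a$ lie in the local ring $\mathcal O_D$ at the generic point of $D$. As the valuation is monomial, Lemma 3.1 gives $\zeta_l\in\mathcal O_D$ for all $l$. Hence $\eta\in U(\mathcal O_D)$.

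We show in the same way that $x\in N(\mathcal O_D)$. The element $w^{-1}$ is the one attached to the standard parabolic $P'=L'N'$ with $L'=w^{-1}Lw$. Its Tits representative differs from $\dot w^{-1}$ by an element of $T(\mathbb Z)$, which affects only signs. Write $\eta^{-1}=x'\cdot\dot w^{-1}l\dot w$ with $x'\in N'$ and $l\in U_L$. Then
$$b^{-1}=x'\dot w^{-1}\eta',\qquad \eta'=lx^{-1}.$$
So $x\mapsto x'$ identifies $M$ with the variety $M'$ attached to $P'$. Each $\kappa_i(\eta')$ is $\pm\varphi_a$ for some $a$.

Right translation by $\dot w$ on $B_-\backslash G$, read in the big cell $U$, has Jacobian $\pm\Delta^{-2}$. It intertwines the right actions of $U_L$ and $U_{L'}$. Hence $dx'=\pm\Delta^{-2}dx$, and $\omega'=\Delta\,dx'=\pm\omega$. The first paragraph, applied to $M'$, gives $\eta'\in U(\mathcal O_D)$, and so $x\in N(\mathcal O_D)$.

It follows that $b\in B_-(\mathcal O_D)$, so $\Delta$ is a unit. The formula for $\Delta$ now forces $\operatorname{ord}_D\zeta_l=0$ for all $l$. This contradicts the nontriviality of the valuation. ∎

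**Lemma 3.3.** *On $\overline M=P_-\backslash G\supset N$ there are effective divisors $E_a$, disjoint from $M$, with $\operatorname{div}\omega=-\sum E_a$ and $\operatorname{div}\varphi_a\ge-E_a$.*

*Proof.* The map $x\mapsto B_-x\dot w$ identifies $N$ with a Schubert cell. Its closure $\Sigma$ maps birationally to $\overline M$ by $B_-h\mapsto P_-h\dot w^{-1}$.

Let $\Delta_i$ be the principal generalized minors, so that $\Delta=\prod\Delta_i(x\dot w)$. By [Ra, Theorem 4.2], $\partial\Sigma+\sum\operatorname{div}\Delta_i$ is anticanonical on the normal variety $\Sigma$. Units on $N$ are constant, so this divisor is $-\operatorname{div}\omega$.

Let $E_i^-$ be the pushforward of $\operatorname{div}\Delta_i$. Let $E_j^+$ be the Schubert divisors in $\overline M\setminus N$; their sum is the pushforward of $\partial\Sigma$. The pole bounds hold because $\kappa_i$, as a function on the big cell, is a generalized minor divided by $\Delta_i$. ∎

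### The universal family

Let $\Lambda=\{j:S_j\ne\emptyset\}$. Choose a log resolution $\widetilde M\to\overline M$ over $\mathbb Q$ that is an isomorphism over $M$ and has boundary $\bigcup D_i$. Choose it so that, for each $j\in\Lambda$, the functions $1$ and $\varphi_a$ $(a\in S_j)$ generate an invertible sheaf $\mathcal O(\sum_im_{ij}D_i)$. By Lemma 3.2,
$$\delta_i:=\operatorname{ord}_{D_i}\omega+\sum_jm_{ij}\ge0 .$$
Since $\widetilde M(K)$ is compact, this implies
$$\int_{M(K)}\prod_{j\in\Lambda}\max_{a\in S_j}\big(1,|\varphi_a|\big)^{-1}|\omega|<\infty .\tag{3.3}$$
In particular $\mathcal B(c)$ converges absolutely.

Let $\mathcal Z\subset\widetilde M\times C\times\mathbb A^\Lambda$ be defined by the equations $f_j=y_j$, read as sections of these invertible sheaves. It is projective over $C\times\mathbb A^\Lambda$, and it is open in a vector bundle over $\widetilde M$. So it is smooth, and the preimages of the $D_i$, still written $D_i$, have simple normal crossings. Their complement is $M\times C$. By adjunction, $\omega\wedge d\log c$ has divisor $\sum\delta_iD_i$ on $\mathcal Z$.

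Let $Z$ be the slice where $c$ is fixed and $y_1=\dots=y_k=1$. Rescaling $c$ block by block reduces any nonzero values of $y_1,\dots,y_k$ to this case. For general $c$, generic smoothness shows that $Z$ is smooth with simple normal crossing boundary $Z\setminus Y^\circ$, and that $\operatorname{div}\Omega=\sum\delta_iD_i$.

The Hodge-theoretic invariants of the strata are constant for $c$ in a dense open set. We may therefore compute them at a general *rational* $c$.

**Proposition 3.4.** *For general $c$, $Z$ is a log resolution of a Calabi–Yau model containing $Y^\circ$.*

*Proof.* We write the proof in the Calabi–Yau case. In the Fano case, multiply the ambient spaces by the $y_0$-line and replace $\omega$ by $\omega\wedge dy_0$.

Let $H_j\subset\overline M$ be the zero divisor of $f_j-y_j$ as a section of $\mathcal O(\sum_{a\in S_j}E_a)$. Let $\widetilde H_j\subset\widetilde M$ be its zero divisor as a section of $\mathcal O(\sum_im_{ij}D_i)$. For general $c$, the divisor $\sum\widetilde H_j+\sum D_i$ has simple normal crossings.

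The form $\omega/\prod(f_j-y_j)$ has divisor $-\sum H_j$ on $\overline M$, and divisor $-\sum\widetilde H_j+\sum\delta_iD_i$ on $\widetilde M$. Hence $(\overline M,\sum H_j)$ is dlt, and all its log canonical centres meet $M$.

By [Kol, Theorem 4.16], the components of $Y=\bigcap H_j$ are normal log canonical centres of the expected dimension. They are minimal centres, hence disjoint. As $Y$ is a generically reduced local complete intersection, it is normal and Gorenstein. By adjunction $\Omega$ generates its canonical sheaf. The singularities are canonical because $\delta_i\ge0$. ∎

## 4. Proof of Theorem C

By (3.1) we may assume that $c=t\in Z(L)(K)$, with $\nu=\operatorname{val}(t)$ dominant. Put $g=t\dot w$. We identify $\mathcal B(t)$ with a matrix coefficient of a principal series, and then evaluate it by Casselman's method [Ca]. For the analogous identification over finite fields see [CGZ, Theorem 4.5].

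### 4.1. A matrix coefficient

Let $G_1$ and $\mathcal J$ be the preimages in $G(O)$ of $1$ and of $U(\mathbb F_q)$. The formula $\theta=\psi(-\kappa)$ defines characters of both $U(K)$ and $\mathcal J$, and they agree on $U(O)$. The groups $\mathcal J$, $U(O)$ and $N(O)$ have volume one.

For an unramified character $\sigma$ of $T(K)$, let $V_\sigma$ be the space of smooth functions on $G(K)$ that transform on the left under $B_-(K)$ by $\sigma|\rho|^{-1}$. By the Bruhat decomposition, its $(\mathcal J,\theta)$-eigenspace is a line. This line is spanned by the function $\xi$ supported on $B_-(K)U(O)$ with $\xi(1)=1$. Put
$$\Phi_\sigma(h)=\int_{\mathcal J}\theta(j)^{-1}\xi(jh)\,dj=\int_{U(O)}\theta(u)^{-1}\xi(uh)\,du .$$
This function transforms by $\theta$ under $\mathcal J$ on both sides. It is the scalar by which $h$, followed by projection to the eigenline, acts on that line. It therefore depends only on the isomorphism class of $V_\sigma$, so it is $\mathsf W$-invariant in generic $\sigma$.

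**Lemma 4.1.** *If $h\in U(K)gU(K)$ and $\Phi_\sigma(h)\ne0$, then $h\in U(O)gU(O)$.*

*Proof.* Write $h\in\mathcal Jh_0\mathcal J$ with $h_0=\mu(\varpi)\dot v$, where $\dot v\in G(O)$ normalizes $T$.

If $\langle\alpha_i,\mu\rangle<0$, then $h_0^{-1}e_i(O)h_0\subset G_1$, which forces $\Phi_\sigma(h_0)=0$. So $\mu$ is dominant. The same argument on the other side shows that $v^{-1}\mu$ is antidominant.

Let $Q=RN_Q$ be the standard parabolic whose Levi $R$ is the centralizer of $\mu$. Put $w_1=w_Rw_0$. Then $h_0\in\mu(\varpi)R(O)\dot w_1$. Let $Q'=R'N_{Q'}$ be the standard parabolic with $R'=w_1^{-1}Rw_1$. We have
$$h_0^{-1}N_Q^-(\mathfrak p)h_0\subset G_1,\qquad h_0N_{Q'}^-(\mathfrak p)h_0^{-1}\subset N_Q(O),\qquad h_0R'(O)h_0^{-1}=R(O).$$
The Iwahori factorizations of $\mathcal J$ then give $\mathcal Jh_0\mathcal J\subset N_Q(O)R(O)h_0N_{Q'}(O)$. So we may assume $h=\mu(\varpi)r\dot w_1$ with $r\in R(O)$.

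Write the Bruhat decomposition of $r$ in $R(K)$ as $r=u_1r_0u_2$, with $u_1,u_2\in U_R(K)$ and $r_0^{-1}u_1r_0\in U_-$. Since $\dot w_1^{-1}U_R\dot w_1\subset U$, uniqueness of the Bruhat decomposition in $G$ gives $g=\mu(\varpi)r_0\dot w_1$. Thus $r_0=(\nu-\mu)(\varpi)\dot z$, where $\dot z\in R(O)$ represents $z=w_Lw_R$. In particular $w_L$ lies in the Weyl group of $R$, so it fixes $\nu-\mu$.

Let $\lambda$ be an $R$-dominant character. In the Weyl module of $R$ with highest weight $\lambda$, the matrix entry of $r$ from weight $\lambda$ to weight $z\lambda$ equals that of $r_0$. It is integral, so
$$\langle w_R\lambda,\nu-\mu\rangle=\langle z\lambda,\nu-\mu\rangle\ge0 .$$
Thus $\nu-\mu$ pairs nonnegatively with the whole $R$-antidominant cone. But $\nu-\mu$ is $R$-dominant. Using an invariant inner product we get $-|\nu-\mu|^2\ge0$, so $\nu=\mu$.

Now $r_0^{-1}r\in U_-(K)U(K)\cap G(O)=U_-(O)U(O)$. Hence $u_1$ and $u_2$ are integral, and $h=u_1\,g\,\dot w_1^{-1}u_2\dot w_1$ lies in $U(O)gU(O)$. ∎

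### 4.2. The integral equals the matrix coefficient

For $m\ge0$ put $U_m=\rho^\vee(\varpi)^{-m}U(O)\rho^\vee(\varpi)^m$ and $N_m=N\cap U_m$. The compact sets
$$M_m=\{x\in M(K): txt^{-1}\in N_m,\ \eta(x)\in U_m\}$$
exhaust $M(K)$. They are $T(O)$-stable, and they depend on $t$ only through $\nu$.

The product map $N_m\times U_m\to U_mgU_m$, $(x,u)\mapsto xgu$, is bijective. By Lemma 4.1,
$$\Phi_\sigma(g)=\int_{N_m\times U_m}\theta(xu)^{-1}\Phi_\sigma(xgu)\,dx\,du .$$
Left translation by $u_0\in U(O)$ on $U_mgU_m$ preserves $dx\,du$ and multiplies $\theta(xu)$ by $\theta(u_0)$. So we may replace $\Phi_\sigma$ by $\xi$ in the integrand. Substitute $txt^{-1}$ for $x$, use $x\dot w=b\eta^{-1}$, and integrate over $u$. The result is
$$\Phi_\sigma(t\dot w)=\sigma(t)|\rho(t)|\int_{M_m}\psi(W_t)\,\sigma(b)\,|\omega|\qquad\text{for every }m\ge0.\tag{4.1}$$

Take $\sigma=1$. The left side is unchanged when $t$ is multiplied by an element of $Z(L)\cap G_1$. By (3.1), the integral $\int_{M_m}\psi(W_{c'})|\omega|$ is therefore the same for all $c'\in t\cdot(1+\mathfrak p)^A$. Average over $c'$, using
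$$\operatorname{avg}_{s\in1+\mathfrak p}\psi(sz)=\psi(z)\,[z\in O].\tag{4.2}$$
Here and below $[\,\cdot\,]$ around a condition denotes its indicator. Letting $m\to\infty$ gives
$$\mathcal B(t)=q^d|\rho(t)|^{-1}\Phi_1(t\dot w).\tag{4.3}$$
If $\nu=0$, then $M_0=M(O)$. So (4.1) with $m=0$ proves part 1.

### 4.3. Evaluation

Let $\nu$ be ample. Write $V=V_\sigma$, $L_1=L\cap G_1$ and $e^\mu=\sigma(\mu(\varpi))$. Let $\mathrm{pr}$ denote averaging over $G_1$.

By the geometric lemma, the Jacquet module $V_N$ has a filtration whose quotients are unramified principal series of $L$, indexed by $v\in\mathsf W/\mathsf W_L$. The element $t$ acts on them by $|\rho(t)|e^{v\nu}$. By Jacquet's lemma, the map $V^{G_1}\to(V_N)^{L_1}$ is onto and intertwines $\mathrm{pr}\circ t$ with $t$.

Since $t^{-1}N^-(O)t\subset G_1$, the operator $\mathrm{pr}\circ t$ maps $V^{G_1}$ into $V^{G_1N^-(O)}$. So this last space surjects onto $(V_N)^{L_1}$. Both spaces have dimension $|\mathsf W/\mathsf W_L|\cdot\#(L/(B\cap L))(\mathbb F_q)$, so the surjection is an isomorphism.

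It follows that $\Phi_\sigma(t\dot w)$ is obtained by applying $t$ to the image of $\dot w\xi$ in $V_N$, and then a linear functional independent of $t$. For generic $\sigma$, and all $t$ with ample $\nu$, we get
$$|\rho(t)|^{-1}\Phi_\sigma(t\dot w)=\sum_{v\in\mathsf W/\mathsf W_L}C_v(\sigma)\,e^{v\nu}.$$
By (4.1) the left side is a Laurent polynomial in $\sigma$, so the $C_v$ are rational functions. By $\mathsf W$-invariance, $C_v=v(C_1)$.

To find $C_1$, suppose $|e^{-\beta^\vee}|$ is small for all positive roots $\beta$. Replace $t$ by its powers in (4.1), with $m=0$, and pass to the limit. Dominated convergence gives
$$C_1=\int_{N(K)}\xi(x\dot w)\,dx .$$
This standard intertwining integral factors into rank-one intertwining operators along the reduced word of $w$. Each of them maps the eigenline to the eigenline. By (3.2), the $l$-th one acts by the scalar
$$\int_O\psi(-\zeta)\,e^{-\operatorname{val}(\zeta)\beta_l^\vee}\frac{d\zeta}{|\zeta|}=-\frac1q\cdot\frac{1-qe^{-\beta_l^\vee}}{1-e^{-\beta_l^\vee}} .$$
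Therefore
$$q^d|\rho(t)|^{-1}\Phi_\sigma(t\dot w)=(-1)^d\sum_{v\in\mathsf W/\mathsf W_L}v\Big(e^\nu\prod_{l=1}^d\frac{1-qe^{-\beta_l^\vee}}{1-e^{-\beta_l^\vee}}\Big).$$
By the Atiyah–Bott fixed point formula, the right side is the $T^\vee$-equivariant version of $\langle\mathcal O_F(\nu)\rangle$. Both sides are Laurent polynomials in $\sigma$. Setting $\sigma=1$ and using (4.3) proves part 2. ∎

## 5. A weight bound

Write $H^*_{dR}(V,f)$ for the cohomology of the algebraic twisted de Rham complex $(\Omega_V^\bullet,d+df)$.

**Proposition 5.1.** *For every $c\in C(\mathbb C)$ and $i\ne d$, $H^i_{dR}(M,W_c)=0$.*

*Proof.* Since $M$ is affine, only $i<d$ needs proof. We may assume $c=t\in Z(L)$. Put $g=t\dot w$.

In $B_-\backslash G$, let $\mathsf O$ be the open orbit of $U$, and let $\mathsf O'=\mathsf Og$ be the open orbit of $U'=g^{-1}Ug$. The character $\kappa$ of $U$ and its conjugate $\kappa'$ on $U'$ define functions on these orbits. The map $(x,l)\mapsto B_-\,txt^{-1}l\,g$ identifies $M\times U_L$ with $\mathsf O\cap\mathsf O'$, and $W_t$ with $\kappa'-\kappa$. So it suffices to study $H^*_{dR}(\mathsf O\cap\mathsf O',\kappa'-\kappa)$.

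Let $\mathcal D$ be the sheaf of differential operators on $B_-\backslash G$. Put $\mathcal E=\mathcal D\otimes^L_{\mathcal U(\mathfrak u')}\mathbb C_{-\kappa'}$. On $\mathsf O'$ this is the rank-one connection $e^{-\kappa'}$. Its cohomology sheaves are $(U',-\kappa')$-equivariant, hence holonomic. The character $\kappa'$ is nontrivial on the stabilizer of every point outside $\mathsf O'$, so $\mathcal E$ restricts to zero on all other orbits. Thus $\mathcal E$ is the $!$-extension of $e^{-\kappa'}$.

Take $R\mathrm{Hom}$ from $\mathcal E$ to the $*$-extension of $e^{-\kappa}$ from $\mathsf O$. This gives
$$H^i_{dR}(\mathsf O\cap\mathsf O',\kappa'-\kappa)=H^i(\mathfrak u',\mathcal V\otimes\mathbb C_{\kappa'}),\qquad \mathcal V=\mathbb C[\mathsf O]e^{-\kappa}.$$

The $\mathfrak g$-module $\mathcal V$ has an infinitesimal character. The operators $e+\kappa(e)$, $e\in\mathfrak u$, act locally nilpotently on it, with one-dimensional common kernel. By the Kostant–Skryabin equivalence [Kos, Sk],
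$$\mathcal V\cong\mathcal U(\mathfrak g)\otimes_{Z(\mathfrak g)\otimes\mathcal U(\mathfrak u)}\mathbb C .$$
Bases of $\mathfrak u_-$ and $\mathfrak u$, together with the basic invariants, form a homogeneous system of parameters of $\operatorname{Sym}\mathfrak g$. By Poincaré–Birkhoff–Witt,
$$\mathcal U(\mathfrak g)\cong\mathcal U(\mathfrak u_-)\otimes\mathbb C^{|\mathsf W|}\otimes Z(\mathfrak g)\otimes\mathcal U(\mathfrak u).$$
So $\mathcal V$ is free over $\mathcal U(\mathfrak u_-)$.

The ideal $\mathfrak n'=\operatorname{Ad}(g^{-1})\mathfrak n$ of $\mathfrak u'$ lies in $\mathfrak u_-$ and has dimension $d$. Hence $\mathcal V\otimes\mathbb C_{\kappa'}$ is free over $\mathcal U(\mathfrak n')$, and its $\mathfrak n'$-cohomology is concentrated in degree $d$. The Hochschild–Serre spectral sequence finishes the proof. ∎

For $J\subset\{1,\dots,k\}$ put $Y_J^\circ=\{x\in M: f_j(x)=1\text{ for }j\in J\}$. Define
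$$\mathcal H=\sum_J(-\mathbb L)^{|J|-k}\,[Y_J^\circ,f_0].$$

**Proposition 5.2.** *For general $c$, every monomial of $\epsilon(\mathcal H)$ has total degree at most $n$.*

*Proof.* By rescaling, we may fix $c$ and use the equations $f_j=y_j$ with general $y\in\mathbb A^k$. Let $\iota$ be the inclusion into $M$ of the complement of these $k$ transversal hypersurfaces. We compute in two ways the groups
$$H^{i+k}_{dR}\Big(M\times\mathbb G_m^k,\ f_0+\sum_{j\ge1}\lambda_j(f_j-y_j)\Big).\tag{5.1}$$

First push forward $e^{f_0+\sum\lambda_jf_j}$ to $\mathbb G_m^k$. The result is a holonomic complex in degrees $\le d$. By Proposition 5.1, all its derived fibres lie in degree $d$. By the cosupport criterion it is a single module in degree $d$. The Fourier transform of its direct image to $\mathbb A^k$ is again a holonomic module, hence a vector bundle near a general $y$. So (5.1) vanishes for $i\ne d$.

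Next push forward to $M$. The Fourier transform on $\mathbb A^1$ exchanges the $*$- and $!$-extensions of $\mathcal O_{\mathbb G_m}$. By transversality, (5.1) is therefore the $i$-th de Rham cohomology of $\iota_!\mathcal O\otimes e^{f_0}$ on $M$.

For a regular holonomic module $\mathcal P$ on the $z$-line, $\mathcal P\otimes e^z$ has cohomology in one degree only. Its dimension is the total dimension of the vanishing cycles of $\mathcal P$. Put $\mathcal K=Rf_{0*}\iota_!\mathbb Q$. We conclude that ${}^pH^i\mathcal K$ is constant for $i\ne d$.

The sheaf $\iota_!\mathbb Q$ is an iterated extension of the complexes $\mathbb Q_{Y_J^\circ}[-|J|]$. So it has weights $\ge-k$, and so does $\mathcal K$. Thus ${}^pH^d\mathcal K$ has weights $\ge d-k=n$.

By Poincaré duality on each $Y_J^\circ$, the class $\mathcal H$ is $(-1)^k\mathbb L^n$ times the class of the Verdier dual of $\mathcal K$. Its nonconstant constituents therefore have weights $\le n$. ∎

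## 6. Counting points

Let the residue characteristic of $K$ be large. For $c\in C(K)$ and $y\in O^\Lambda$, define
$$\mathcal N(c,y)=q^d\operatorname{avg}_{c'\in c(1+\mathfrak p)^A}\operatorname{vol}_{|\omega|}\{x\in M(K): f_j(c',x)-y_j\in\mathfrak p\ \text{ for all }j\in\Lambda\}.$$
If $c\in C(O)$, this is an integral over the $O$-points of $\mathcal Z$ that lie above the reduction of $(c,y)$. Integrating over each residue disc, as in Denef's formula [De], gives
$$\mathcal N(c,y)=\sum_J\#(D_J)_{c,y}(\mathbb F_q)\prod_{i\in J}\gamma_i(q).\tag{6.1}$$

On the other hand, $[z\in\mathfrak p]=\int_O\psi(\lambda z)\,d\lambda$. Together with (4.2), this gives
$$\mathcal N(c,y)=\int_{O^\Lambda}\psi(-\lambda\cdot y)\,\mathcal B(\lambda c)\,d\lambda ,\tag{6.2}$$
where $(\lambda c)_a=\lambda_jc_a$ for $a\in S_j$. The interchange of integrals is justified by (3.3).

Put $\Theta_j=(\mathcal L_j-1)/(q-\mathcal L_j)\in K_0(F)\otimes\mathbb Q$. For $z\in O$ with reduction $\bar z$, we have
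$$\int_{O^\times}\psi(\lambda z)\,d\lambda=[\bar z=0]-q^{-1},\qquad \int_O\psi(\lambda z)\,\mathcal L_j^{\operatorname{val}\lambda}\,d\lambda=[\bar z=0]+\Theta_j .$$
The second integral converges because $\mathcal L_j$ is unipotent in $K$-theory. Since $-\Theta_j=(1-\mathcal L_j^{-1})/(1-q\mathcal L_j^{-1})$, the Koszul resolution and the conormal sequence give
$$\langle\Theta_1\cdots\Theta_k\rangle=(-1)^n\chi_{-q}(X).$$
In the Fano case let $X'\subset X$ be a smooth anticanonical section. It corresponds to the Calabi–Yau partition with the $k+1$ blocks $S_0,\dots,S_k$. Then $\langle\Theta_0\cdots\Theta_k\rangle=(-1)^{n-1}\chi_{-q}(X')$.

Let $c\in C(O)$. The class $\bigotimes\mathcal L_j^{\operatorname{val}\lambda_j}$ is ample unless every $\lambda_j$ is a unit. So Theorem C evaluates the integrand of (6.2) almost everywhere, and we obtain
$$\begin{aligned}\mathcal N(c,y)={}&\sum_{x\in M(\mathbb F_q)}\prod_{j\in\Lambda}\big([f_j(x)=\bar y_j]-q^{-1}\big)\\&+\Big\langle\prod_{j\in\Lambda}\big([\bar y_j=0]+\Theta_j\big)\Big\rangle-\langle1\rangle\prod_{j\in\Lambda}\big([\bar y_j=0]-q^{-1}\big).\end{aligned}\tag{6.3}$$

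**Proposition 6.1.** *Put $\Pi(q)=(-1)^n\big(\chi_{-q}(X)-q^{-k}\chi_{-q}(F)\big)$. For general $c$,*
$$E_{\rm st}(Y,f_0)=\epsilon(\mathcal H)+\Pi(uv).$$
*In the Fano case, the ordinary stringy $E$-function of the total space is*
$$E_{\rm st}(Y)=(-1)^n\big(\chi_{-uv}(X)-uv\,\chi_{-uv}(X')\big).$$

*Proof.* Take $c$ rational and set $y_1=\dots=y_k=1$.

In the Calabi–Yau case, (6.3) is the point count of $\mathcal H$, plus $\Pi(q)$. In the Fano case, (6.3) is the sum of three terms: the point count of $\mathcal H$ over $\bar y_0$, the term $[\bar y_0=0]\,\Pi(q)$, and the point count of a constant virtual family over $\mathbb A^1$. The last family is killed by $\epsilon$. Compare with (6.1), clear denominators, and apply Lemma 2.1. This gives the first formula.

For the second, sum (6.3) over $\bar y_0\in\mathbb F_q$. The first and third terms of (6.3) sum to zero. The middle term sums to $\langle(1+q\Theta_0)\Theta_1\cdots\Theta_k\rangle$. Apply Lemma 2.1 with the zero map to $\mathbb A^1$. ∎

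**Proposition 6.2.** *For general $c$, $E_{\rm st}(Y,f_0;u,1)=(-1)^n\chi_{-u}(X)$.*

*Proof.* First consider the Calabi–Yau case, where we also allow $n=0$. We compute in a degeneration of the mirror family.

Fix $e\ge1$. Pull $\mathcal Z$ back to $C\times\mathbb G_m^k\times\mathbb G_m$, with coordinates $(c,y,s)$, by multiplying the $c_a$ with $a\in S_1$ by $s^e$. Extend the pullback to a smooth $\mathbb Q$-variety $\mathcal Z_e$, projective over $C\times\mathbb G_m^k\times\mathbb A^1$. Choose it so that $\operatorname{div}(s)=\sum m_iV_i$ and the closures of the $D_i$ have simple normal crossings. The form $\omega\wedge d\log c\wedge d\log s$ has order $\delta_i$ along $D_i$, and some order $\nu_i-1$ along $V_i$.

Fix a general rational $(c,y)$ and a formal variable $z$. Integrate $z^{\operatorname{val}s}$ against the absolute value of this form, over the $O$-points above the reduction of $(c,y,0)$.

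When $\operatorname{val}s\ge1$, part 2 of Theorem C applies to the whole integrand of (6.2). So $\mathcal N=\langle\Theta_1\cdots\Theta_k\rangle$ there, and the integral equals
$$q^{-d-|A|-1}(q-1)(-1)^n\chi_{-q}(X)\,\frac z{1-z}.$$
By Denef's formula it also equals
$$q^{-d-|A|-1}\sum_{J,\ J'\ne\emptyset}\#(D_J\cap V_{J'}^\circ)_{c,y}(\mathbb F_q)\prod_{i\in J}\gamma_i(q)\prod_{i\in J'}\frac{q-1}{q^{\nu_i}z^{-m_i}-1}.$$
Here $V_{J'}^\circ$ is the set of points that lie on $V_i$ exactly for $i\in J'$. Let $z\to\infty$ in this identity of rational functions, and apply Lemma 2.1:
$$\sum_J\prod_{i\in J}\gamma_i(uv)\sum_{J'\ne\emptyset}E_c\big((D_J\cap V_{J'}^\circ)_{c,y}\big)(1-uv)^{|J'|-1}=(-1)^n\chi_{-uv}(X).$$

The inner sum is the Hodge–Deligne polynomial of the unipotent part of the limit mixed Hodge structure of the family $D_J$ at $s=0$ [St, DL]. Choose $e$ divisible by all the multiplicities $m_i$ of $\mathcal Z_1$. Then all these monodromies are unipotent. The limit Hodge filtration has the same graded dimensions as that of a nearby fibre. Setting $v=1$ proves the Calabi–Yau case.

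In the Fano case, a general fibre of $Y$ is a Calabi–Yau model for $X'$. By (2.2), Proposition 6.1, Serre duality and the case just proved,
$$E_{\rm st}(Y,f_0;u,1)=(-1)^n\big(\chi_{-u}(X)-\chi_{-u}(X')\big)-(-1)^{n-1}\chi_{-u}(X')=(-1)^n\chi_{-u}(X).\qquad∎$$

## 7. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** Existence is Proposition 3.4. Put $R(u,v)=(-u)^nE(X;u^{-1},v)$. By Proposition 6.1, the difference $E_{\rm st}(Y,f_0)-R$ is a Laurent polynomial. We show that it vanishes.

By the Lefschetz theorem, $h^{p,r}(X)=0$ unless $p=r$ or $p+r=n$. For $2p>n$, Poincaré duality on $X$ and on $F$ gives
$$h^{p,p}(X)=b_{2(n-p)}(F)=b_{2(p+k)}(F).$$
Hence the part of $\Pi(uv)$ of total degree greater than $n$ is
$$\sum_{2p>n}h^{p,n-p}(X)\,(uv)^p .$$
This is also the part of $R$ of total degree greater than $n$. By Propositions 5.2 and 6.1, the difference has no terms of total degree greater than $n$.

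Both $E_{\rm st}(Y,f_0)$ and $R$ satisfy (2.1) with $m=n$. So the difference is homogeneous of degree $n$. By Serre duality $R(u,1)=(-1)^n\chi_{-u}(X)$, so the difference vanishes at $v=1$ by Proposition 6.2. A homogeneous Laurent polynomial that vanishes at $v=1$ is zero. ∎

**Proof of Corollary B.** A crepant terminalization of the model in Proposition 3.4 exists by [BCHM, Corollary 1.4.3].

Let $Y$ be any terminal Calabi–Yau model. Let $Z\to Y$ be a log resolution with exceptional divisors $D_i$, so that all $\delta_i\ge1$. Every component of $Z$ dominates $\mathbb A^1$, because the coefficient of $(uv)^n$ in Theorem A is $h^{0,n}(X)=0$.

Apply Theorem A to $X'$ and set $v=0$. Since $\gamma_i(0)=0$, a general fibre satisfies $h^{p,0}(Z_y)=h^{n-1-p,0}(X')$. So $Z_y$ is connected, and $H^1(Z_y)=H^{2n-3}(Z_y)=0$.

By the decomposition theorem, $\mathcal S={}^pH^{2n-2}(Rf_{0*}\mathbb Q_Z)$ is then supported at points, and $R^{2n-2}f_{0*}\mathbb Q_Z=\mathbb Q\oplus\mathcal S$. The stalks of the latter sheaf count the components of the fibres. Hence
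$$\dim H^{2n-2}(Z,Z_y)=k_{LG}(Z).$$

Expand $E_{\rm st}(Y,f_0)$ in decreasing total degree, using $\gamma_i(uv)=-1+O((uv)^{-1})$. Strata with $|J|\ge2$ do not contribute in degree $2n-2$. A divisor $D_i$ contributes $-(uv)^{n-1}$ in that degree if it lies in a fibre, and nothing otherwise. So the coefficients of total degree $2n-2$ add up to
$$k_{LG}(Z)-\#\{i: D_i\text{ lies in a fibre}\}=k_{LG}(Y).$$
By Theorem A, this sum is $\sum_{r-p=n-2}h^{p,r}(X)$, which equals $h^{1,n-1}(X)$ for $n\ge3$. ∎
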